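\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Z}{\mathbb{Z}}

\title{An alternative for the subgroups of Thompson's group $V$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated subgroup of the group of units of a Cuntz inverse monoid, that is, of a Thompson group $V=V_{n,1}$, either contains a lamplighter group or embeds, up to finite index and finite kernel, in a direct product of free groups.
We also prove that a finitely generated acylindrically hyperbolic group embeds in $V$ if and only if it is virtually free.
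In particular, $V$ does not contain the fundamental group of any closed hyperbolic surface.

\medskip
\noindent
2020 {\em Mathematics Subject Classification}: 20F65, 20E07, 20F67, 20M18, 37B05.
\end{abstract}

\maketitle

\section{Statement of the theorems}

Non-commutative Stone duality \cite{L} makes it possible to study the group of units of a boolean inverse monoid through a topological groupoid.
In the principal example of \cite{L}, the groupoid is the Cuntz groupoid and the group of units is the Thompson group $V_{n,1}$.
A basic problem is to decide which groups occur inside it.
The purpose of this paper is to show that, in the absence of wreath products, the only finitely generated ones are essentially the obvious ones.
We first fix our notation and state the results, and then compare them with earlier work.

Fix an alphabet with $n\geq 2$ letters and let $X$ be the Cantor space of right-infinite strings over it.
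The group $V=V_{n,1}$ consists of the homeomorphisms $g$ of $X$ with the following property: each $x\in X$ has a finite prefix $u$ for which there is a finite string $v$ such that
$$g(uw)=vw \quad \text{for all } w\in X.$$
In this situation put $\delta(g,x)=|v|-|u|$.
This integer does not depend on the choice of $u$, is locally constant in $x$, and satisfies
$$\delta(gh,x)=\delta(g,hx)+\delta(h,x).$$
The {\em Cuntz groupoid} consists of the triples $(vw,|v|-|u|,uw)$, and its element $(gx,\delta(g,x),x)$ is the {\em germ} of $g$ at $x$.

By a {\em lamplighter group} we mean a restricted wreath product $C\wr\Z$, where $C$ is a non-trivial cyclic group, finite or infinite.

\begin{theoremA}
Let $G$ be a finitely generated subgroup of $V$.
Then exactly one of the following holds.
\begin{enumerate}
\item $G$ contains a lamplighter group.
\item Some subgroup of finite index in $G$ admits a homomorphism with finite kernel to a direct product of finitely many free groups.
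\end{enumerate}
\end{theoremA}

An isometric action on a metric space is {\em acylindrical} if for each $\varepsilon>0$ there are $r$ and $L$ such that, whenever $p$ and $q$ are at distance at least $r$, at most $L$ group elements move both $p$ and $q$ by at most $\varepsilon$.
A group is {\em acylindrically hyperbolic} if it is not virtually cyclic and acts acylindrically, with unbounded orbits, on a Gromov hyperbolic geodesic space \cite{O}.
Such a group may contain lamplighter groups, so our second result is not a consequence of the first.

\begin{theoremB}
A finitely generated acylindrically hyperbolic group embeds in $V$ if and only if it is virtually free.
\end{theoremB}

It follows that the hyperbolic subgroups of $V$ are precisely the finitely generated virtually free groups, and that a finitely generated torsion-free subgroup of $V$ is free or contains $\Z^2$.
The theorems also determine which finitely generated free products, and which finitely generated groups of integer matrices, embed in $V$.
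These consequences are stated in Corollaries~\ref{cor:A} and~\ref{cor:B}.

Several obstructions to embedding a group in $V$ were known before.
R\"over \cite{R} proved that the finitely generated torsion subgroups are finite.
Bleak and Salazar-D\'{\i}az \cite{BS} proved that $\Z^2\ast\Z$ does not embed, and Corwin and Haymaker \cite{CH} deduced which right-angled Artin groups do.
Bleak, Matucci and Neunh\"offer \cite{BMN} showed that cyclic subgroups are undistorted.
Hurtado and Militon \cite{HM} showed that a finitely generated subgroup has a finite orbit in $X$ or contains a non-abelian free group.
None of these results excludes any hyperbolic group, and the question of whether $V$ contains a closed hyperbolic surface group was left open; see \cite{BMN,BS,BCR} for the embedding problem in general.
For Thompson's group $F$, Guba and Sapir \cite{GS} proved that every non-abelian subgroup contains $\Z\wr\Z$.
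Theorem~A is a counterpart of their result for $V$.

The work closest to ours in method is \cite{BS}, from which we take the strategy of manufacturing elements of small support.
The description of the dynamics of a single element is due to Brin \cite{B}, and products of high powers are used in \cite{HM} much as they are here.
The connection between free orbits and virtually free groups is due to Bennett and Bleak \cite{BB}.
The main new step is Proposition~\ref{prop:key}.
It says that, on a suitable minimal set and up to finite index, an element which is trivial near one point of a smallest attractor is trivial near all of them.
It replaces the fact that a minimal action on the circle which is not equicontinuous is a finite cover of a proximal one \cite{Gh}.
The use of minimality to spread stabilizers in Section~3 is familiar from \cite{LM}.

\section{The proof}

We prove Theorem~A in this section.
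The argument has three stages: we find one element whose support is that of the whole group, we analyse the action on each minimal set, and we put the minimal sets together.

The {\em support} $\supp g$ of $g\in V$ is the closure of the set of points moved by $g$.
It is clopen, because a map $uw\mapsto vw$ with $u\neq v$ fixes at most one point.
We say that $g$ is {\em trivial near} $x$ if $x\notin\supp g$.
For $G\leq V$ and $F\subseteq X$, put
$$G^0_F=\{g\in G\colon F\cap\supp g=\emptyset\},$$
and write $G^0_x$ when $F=\{x\}$.

\begin{lemma}\label{lem:germ}
Let $g\in V$ fix $x$.
\begin{enumerate}
\item $g$ is trivial near $x$ if and only if $\delta(g,x)=0$.
\item If $\delta(g,x)>0$ then $x$ has arbitrarily small clopen neighbourhoods $O$ such that $gO\subseteq O$ and $g^m$ converges to $x$ uniformly on $O$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $g(uw)=vw$, where $u$ is any sufficiently long prefix of $x$.
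Then $v$ is also a prefix of $x$.
If $|v|=|u|$ then $v=u$.
If $|v|>|u|$ then $v=up$ with $p$ non-empty, and $g^m(uw)=up^mw$.
\end{proof}

The next lemma is a variant of a result in \cite{BB}.

\begin{lemma}\label{lem:tree}
Let $G\leq V$ be finitely generated and let $N$ be a normal subgroup of $G$.
If $N$ is a subgroup of finite index in $G^0_x$ for some $x\in X$, then $G/N$ is virtually free.
\end{lemma}
\begin{proof}
Form a graph $T$ whose vertices are the elements $(y,k,x)$ of the Cuntz groupoid with last coordinate $x$.
Join $(y,k,x)$ to $(y',k-1,x)$, where $y'$ is $y$ with its first letter deleted.
This graph is connected and $(n+1)$-regular.
It is a tree, since every vertex has only one neighbour with smaller middle coordinate.

By Lemma~\ref{lem:germ}(1), two elements $g,g'\in G$ have the same germ at $x$ precisely when $g'\in gG^0_x$.
Taking germs therefore gives a map $f\colon G/N\rightarrow T$ with fibres of bounded size.
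There is a constant $c$ such that $f(q)$ and $f(sq)$ are at distance at most $c$ for all $q\in G/N$ and all $s$ in a finite generating set.
To each vertex of $T$ attach the inverse image under $f$ of the ball of radius $c$ about it.
These sets form a tree decomposition of bounded width of the Cayley graph of $G/N$.
A finitely generated group whose Cayley graph has finite tree-width is virtually free \cite{KL}.
\end{proof}

For $t\in V$, let $t^+$ be the set of fixed points $x$ of $t$ with $\delta(t,x)>0$, and let $t^-$ be the set of those with $\delta(t,x)<0$.
Both sets are finite.
We call $t$ {\em tidy} if $t^m$ converges to the set $t^+$ uniformly on compact subsets of $\supp t\setminus t^-$, and $t^{-m}$ converges to $t^-$ uniformly on compact subsets of $\supp t\setminus t^+$.
The following comes from Brin's theory of revealing pairs; see \cite[Section~10]{B}, \cite{Cent} and \cite{HM}.

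\begin{lemma}\label{lem:tidy}
Every element of $V$ has a positive power which is tidy.
\end{lemma}

We shall use the following immediate properties of a tidy element $t$.
Every periodic point of $t$ is fixed.
Each positive power of $t$ is tidy, with the same support and the same sets $t^{\pm}$.
Finally, $\delta(t^m,\cdot)$ tends to $+\infty$ uniformly on compact subsets of $\supp t\setminus t^-$.
Observe also that if $t$ is a tidy positive power of $g$, then $\supp t$ is the set of points near which no positive power of $g$ is trivial.

\begin{lemma}\label{lem:union}
If $s$ and $t$ are tidy, then $\langle s,t\rangle$ contains a tidy element with support $\supp s\cup\supp t$.
\end{lemma}
\begin{proof}
Let $p\in t^+$ and $q\in t^-$.
At most one integer $m$ satisfies $s^mp=q$, for otherwise $p$ would be periodic, and hence fixed, under $s$, giving $p=q$.
There is therefore a positive power $h$ of $s$ such that $h^j(t^+)\cap t^-=\emptyset$ for all $j\geq 1$.

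Put $S=\supp t$.
We claim that there is a $J$ such that every point of $S$ which returns to $S$ under $h$ does so within $J$ steps.
By Lemma~\ref{lem:germ}(2), we may cover $h^+$ by open sets $O$ with $hO\subseteq O$, each of them contained in $S$ or disjoint from $S$.
The compact set $hS\setminus S$ contains no fixed point of $h$, so some positive power of $h$ maps it into the union of these sets.
The claim follows.

Choose open neighbourhoods $U$ of $t^+$ and $W$ of $t^-$ with $h^jU\cap W=\emptyset$ for $1\leq j\leq J$.
Let $c$ bound $|\delta(h^j,\cdot)|$ for these $j$.
If $m$ is large, then for all $y\in S$ we have the following:
\begin{enumerate}
\item[(a)] if $y\notin W$, then $t^my\in U$ and $\delta(t^m,y)>c$;
\item[(b)] if $t^my\notin U$, then $\delta(t^m,y)<-c$.
\end{enumerate}
Put $g=ht^m$.
It suffices to show that if a positive power of $g$ is trivial near $x$, then $x\notin\supp s\cup S$.

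Suppose that the finite $g$-orbit of $x$ meets $S$, successively in the points $y_1,\ldots,y_r$, with indices read modulo $r$.
Near $y_i$, the power of $g$ which leads to $y_{i+1}$ agrees with $h^{j_i}t^m$ for some $1\leq j_i\leq J$.
Our assumption on $x$ gives
$$\sum_{i=1}^r\delta(h^{j_i}t^m,y_i)=0.$$
If $t^my_i\in U$ for one $i$, then $y_{i+1}\notin W$, and so $t^my_{i+1}\in U$ by (a).
In that case no $y_i$ lies in $W$, and every term of the sum is positive.
Otherwise every term is negative by (b).
Both cases are impossible.
Thus the orbit of $x$ misses $S$, and $g$ agrees with $h$ near each of its points.
It follows that a positive power of $h$ is trivial near $x$, so $x\notin\supp s$.
\end{proof}

The following is a local form of R\"over's theorem on torsion subgroups.

\begin{lemma}\label{lem:local}
Let $G\leq V$ be finitely generated and let $x\in X$.
Then either a subgroup of finite index in $G$ fixes a neighbourhood of $x$ pointwise, or $x$ lies in the support of a tidy element of $G$.
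\end{lemma}
\begin{proof}
Take a finite symmetric generating set.
Choose $L$ so that each generator has the form $uw\mapsto vw$ on each set $uX$ with $|u|=L$.
Let $s_1,\ldots,s_m$ be generators, put $g_l=s_l\cdots s_1$, and let $u$ be a prefix of a point $y$.
Induction on $m$ gives the following.
\begin{enumerate}
\item[$(\ast)$] If $|u|+\delta(g_l,y)\geq L$ for $0\leq l<m$, then $g_m$ has the form $uw\mapsto vw$ on the whole of $uX$.
\end{enumerate}

Suppose that $|\delta(g,x)|\leq b$ for all $g\in G$, and let $u$ be the prefix of $x$ of length $L+b$.
By $(\ast)$, the elements of $G$ have only finitely many different restrictions to $uX$.
Hence the pointwise stabilizer of $uX$ has finite index.

Suppose instead that there is no such bound.
Taking inverses if necessary, we find $y\in Gx$ and a product $g_m$ as above for which $\delta(g_m,y)$ is as large as we please.
The sequence $k_l=\delta(g_l,y)$ starts at $0$ and has bounded increments.
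So we can arrange that there are more than $n^L$ indices $i$ such that $k_l>k_i$ for all $l>i$.
For two of them, say $i<j$, the points $g_iy$ and $g_jy$ have the same prefix $u$ of length $L$.
By $(\ast)$, the element $g_jg_i^{-1}$ has the form $uw\mapsto upw$ on $uX$, with $p$ non-empty.
No positive power of it is trivial near $g_iy$.
Since $g_iy\in Gx$, a tidy power of a suitable conjugate has $x$ in its support.
\end{proof}

A {\em minimal set} for an action on a compact space is a minimal non-empty closed invariant subset.

\begin{proposition}\label{prop:prep}
Every finitely generated subgroup of $V$ has a subgroup $G$ of finite index containing a tidy element $t$ with the following properties.
\begin{enumerate}
\item Every element of $G$ is supported in $Y=\supp t$.
\item $G$ has finitely many minimal sets in $Y$, and each of them is minimal for every subgroup of finite index in $G$.
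\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:local} and compactness, $X$ is covered by the supports of finitely many tidy elements $t_i$ together with an open set fixed pointwise by a subgroup $H$ of finite index.
Replacing the $t_i$ by powers, we may assume that they lie in $H$.
Lemma~\ref{lem:union} gives a tidy $t\in H$ such that (1) holds for $H$.

A subgroup of finite index in $H$ contains a positive power of $t$.
Each of its minimal sets in $Y$ therefore meets $t^+\cup t^-$, so it has at most $|t^+\cup t^-|$ of them.
Choose $G$ of finite index in $H$ with as many as possible, and replace $t$ by a power lying in $G$.
If $G'$ is normal and of finite index in $G$, then each minimal set of $G$ is the union of the translates of a minimal set of $G'$.
By the choice of $G$ there is only one such translate, and (2) follows.
\end{proof}

We need two ways of moving a finite set out of the way.

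\begin{lemma}\label{lem:sep}
Let a group $H$ act on a set $M$ and let $P\subseteq M$ be finite.
Then there exists $g\in H$ with $gP\cap F=\emptyset$ in each of the following cases.
\begin{enumerate}
\item $F$ is finite and each point of $P$ has an infinite orbit.
\item $M$ is a compact space, $H$ acts minimally by homeomorphisms, and $F$ is closed and nowhere dense.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is Neumann's separation lemma \cite{N}.

(2) We use induction on $|P|$.
By minimality, finitely many sets $f_i^{-1}(M\setminus F)$ cover $M$.
Fix $p\in P$, and choose $g$ which moves $P\setminus\{p\}$ off the nowhere dense set $\bigcup_i f_i^{-1}F$.
For some $i$ we have $f_igp\notin F$, and then $f_ig$ is as required.
\end{proof}

Theorem~A is unaffected by passing to a subgroup of finite index.
{\em Until its proof is complete, $G$ is non-trivial and $G$, $t$ and $Y$ are as in Proposition~\ref{prop:prep}.}
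Each point of $Y$ is then either fixed by $G$ or has an infinite orbit.
A minimal set in $Y$ is either a fixed point, or is infinite and has no isolated points.

For each minimal set $M\subseteq Y$, consider the normal subgroup $N_M=G^0_M$.
If $M$ is infinite, Lemma~\ref{lem:germ} shows that $N_M$ is the kernel of the action on $M$.
We call $M$ {\em tame} if $G/N_M$ is virtually free and {\em wild} otherwise.
A fixed point $x$ is tame, because $\delta(\cdot,x)$ embeds $G/G^0_x$ in $\Z$.

Let $Z$ be either $Y$ or an infinite minimal set in $Y$.
A finite set $A\subseteq Z$ is an {\em attractor} for $Z$ if, for each compact $C\subseteq Z\setminus A$ and each neighbourhood $W$ of $t^-$, there exists $g\in G$ with $gC\subseteq W$.

\begin{lemma}\label{lem:attr}
With $Z$ as above, the following hold.
\begin{enumerate}
\item For some $k\geq 1$ there is a minimal set $\Omega\subseteq Z^k$ for the diagonal action, such that the coordinates of each element of $\Omega$ are distinct and form an attractor for $Z$.
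\item Let $A$ be an attractor for $Z$, and let $h\in G^0_A$ be trivial near each point of $Z$ fixed by $G$.
Then there exists $w\in G$ such that the sets $w^i(Z\cap\supp h)$, where $i\in\Z$, are pairwise disjoint.
In particular, if $h|_Z\neq 1$ then $h|_Z$ and $w|_Z$ generate a copy of $\langle h|_Z\rangle\wr\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The set $t^+\cap Z$ is an attractor, and the empty set is not.
Let $\alpha\in Z^k$ enumerate an attractor of least size, and let $\beta$ lie in the closure of $G\alpha$.
A compact set which misses the coordinates of $\beta$ also misses those of some $g\alpha$.
Hence the coordinates of $\beta$ form an attractor, and they are distinct by the choice of $k$.
Take $\Omega$ to be any minimal set in the closure of $G\alpha$.

(2) Put $C=Z\cap\supp h$, and let $F$ be the set of points of $t^+\cup t^-$ not fixed by $G$.
Applying Lemma~\ref{lem:sep}(1) to $t^-\cap F$, we obtain $f\in G$ with $f(t^-)\cap F=\emptyset$.
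Since $A$ is an attractor, there exists $g\in G$ with $fgC\cap F=\emptyset$.
But $fgC$ contains no point fixed by $G$, so it is a compact subset of $Y\setminus(t^+\cup t^-)$.
Hence there is an $m\geq 1$ such that $fgC$ is disjoint from $t^jfgC$ for all $j\geq m$.
Take $w=(fg)^{-1}t^m(fg)$.
\end{proof}

We come now to the main step.

\begin{proposition}\label{prop:key}
Let $M\subseteq Y$ be an infinite minimal set and let $\Omega\subseteq M^k$ be as in Lemma~\ref{lem:attr}(1).
Let $\alpha=(\alpha_1,\ldots,\alpha_k)\in\Omega$ and $A=\{\alpha_1,\ldots,\alpha_k\}$.
Then $G^0_A$ has finite index in $G^0_{\alpha_1}$.
Consequently, if $M$ is wild then $G^0_A/N_M$ is infinite.
\end{proposition}
\begin{proof}
The last assertion follows from the first and Lemma~\ref{lem:tree}.
For the first, we may assume that $k\geq 2$.
For $i\neq j$, put
$$\Delta_{ij}=\{(z_i,z_j)\colon z\in\Omega\}.$$
This is a minimal set in $M\times M$ which does not meet the diagonal.
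Let $\Delta$ be the union of the $\Delta_{ij}$.
It is a closed, symmetric and invariant relation, and we write $\Delta(x)=\{y\colon (x,y)\in\Delta\}$.
Throughout the proof, interiors and neighbourhoods are taken relative to $M$ or $M\times M$.

\smallskip
{\em Step 1. Each set $\Delta(\rho)$ is nowhere dense.}

Suppose that $\Delta(\rho)$ has non-empty interior.
Finitely many of its translates cover $M$, so there is a finite set $P$ which meets $\Delta(x)$ for every $x\in M$.
By invariance, every translate of $P$ meets every $\Delta(x)$.
Lemma~\ref{lem:sep}(2) now shows that every $\Delta(x)$ has non-empty interior.

As $O$ runs through a countable basis of non-empty open sets, the closed sets $\{x\colon O\subseteq\Delta(x)\}$ therefore cover $M$.
By Baire's theorem one of them has non-empty interior.
Thus $\Delta$ has non-empty interior, and hence so does some $\Delta_{ij}$.
Being minimal, this $\Delta_{ij}$ is open.
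It is then a finite union of clopen rectangles, so there are only finitely many different sets $\Delta_{ij}(x)$.
The group $G$ permutes these non-empty closed sets, and a subgroup of finite index preserves each of them.
By Proposition~\ref{prop:prep}(2) they are all equal to $M$.
This is impossible, since $x\notin\Delta_{ij}(x)$.

\smallskip
{\em Step 2. Each $a\in G^0_{\alpha_1}$ preserves $A$.}

Suppose that $a\alpha_j\notin A$, so that $j\neq 1$.
Put $R=t^-\cap M$.
By Step~1 and Lemma~\ref{lem:sep}(2), there exists $z\in\Omega$ none of whose coordinates lies in
$$R\cup\bigcup_{\rho\in R}\Delta(\rho).$$
Fix a metric on $M$, and let $U_m$ and $W_m$ be the open $1/m$-neighbourhoods of $A$ and $R$.
Since $A$ is an attractor, there are $g_m\in G$ with
$$g_m(M\setminus U_m)\subseteq W_m.$$
For large $m$ the coordinates of $z$ lie outside $W_m$, so those of $g_m^{-1}z$ lie in $U_m$.
Pass to a subsequence along which $g_m^{-1}z$ converges.
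The limit belongs to $\Omega$, so its $k$ coordinates are distinct and exhaust $A$.
Thus $z$ has two different coordinates $x$ and $y$ with
$$g_m^{-1}x\rightarrow\alpha_1 \quad\text{and}\quad g_m^{-1}y\rightarrow\alpha_j.$$

Put $a_m=g_mag_m^{-1}$ and let $m$ be large.
Since $a$ is trivial near $\alpha_1$, we have $a_mx=x$.
Since $a\alpha_j\notin A$, we have $ag_m^{-1}y\notin U_m$, and so $a_my\in W_m$.
The pairs $(x,a_my)=a_m(x,y)$ lie in the closed set $\Delta$.
Hence $(x,\rho)\in\Delta$ for some $\rho\in R$, contrary to the choice of $z$.

\smallskip
{\em Step 3. If $a\in G^0_{\alpha_1}$ fixes $\alpha_j$, then $a$ is trivial near $\alpha_j$.}

Suppose not.
Replacing $a$ by its inverse if necessary, we have $\delta(a,\alpha_j)>0$.
By Lemma~\ref{lem:germ}(2), there is a neighbourhood $\Omega'$ of $\alpha$ in $\Omega$ such that
$$a^m(z_1,z_j)\rightarrow(z_1,\alpha_j)\quad\text{for all } z\in\Omega'.$$
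So $\Delta(\alpha_j)$ contains the first coordinate of every element of $\Omega'$.
Finitely many translates of $\Omega'$ cover $\Omega$, and the first projection maps $\Omega$ onto $M$.
Hence finitely many translates of $\Delta(\alpha_j)$ cover $M$, contradicting Step~1.

\smallskip
By Steps~2 and~3, the index of $G^0_A$ in $G^0_{\alpha_1}$ is at most $(k-1)!$.
\end{proof}

Elements of small support can also be found inside normal subgroups.

\begin{lemma}\label{lem:normal}
Let $M$ be wild and let $A$ be as in Proposition~\ref{prop:key}.
If $K$ is a normal subgroup of $G$ with infinite image in $G/N_M$, then $K\cap G^0_A$ is not contained in $N_M$.
\end{lemma}
\begin{proof}
Suppose first that $K$ has an orbit of finite size $r$ in $M$.
The points of $M$ whose $K$-orbits have size at most $r$ form a closed $G$-invariant set, which must be $M$.
Thus the pointwise stabilizer of $A$ has finite index in $K$, and so contains an element $h\notin N_M$.
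Now $h^{r!}$ acts trivially on $M$, so it belongs to $N_M=G^0_M$.
Hence $\delta(h,x)=0$ for all $x\in A$, and $h\in G^0_A$.

Suppose now that all the orbits of $K$ in $M$ are infinite, and put $R=t^-\cap M$.
By Lemma~\ref{lem:sep}(1) there are $b\in K$ and $f\in G$ with $bR\cap R=\emptyset$ and $f(R\cup bR)\cap A=\emptyset$.
Choose a neighbourhood $W$ of $R$ in $M$ such that
$$bW\cap W=\emptyset\quad\text{and}\quad f(W\cup bW)\cap A=\emptyset.$$
By Proposition~\ref{prop:key}, the set $G^0_A\setminus N_M$ is non-empty.
Since $A$ is an attractor, an element of this set has a conjugate $a$ with $\emptyset\neq M\cap\supp a\subseteq W$.
The element $h=a^{-1}bab^{-1}$ lies in $K$, acts non-trivially on $M$, and satisfies $M\cap\supp h\subseteq W\cup bW$.
So $fhf^{-1}$ lies in $K\cap G^0_A$ but not in $N_M$.
\end{proof}

Our last lemma will allow us to lift a lamplighter group through a finite kernel.
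We write $[a,b]=a^{-1}b^{-1}ab$.

\begin{lemma}\label{lem:per}
Let $c,h,w\in V$.
Then $\{m\geq 0\colon [h,w^mhw^{-m}]=c\}$ is eventually periodic.
\end{lemma}
\begin{proof}
The words representing non-identity elements of $V$ form a context-free language \cite{LS}, and this holds for every finite generating alphabet \cite{HRRT}.
Take an alphabet containing letters for $h$, $h^{-1}$ and $c^{-1}$, and four further letters $b_1,b_2,b_3,b_4$ representing $w,w^{-1},w,w^{-1}$.
Intersect the language with the regular language $h^{-1}b_1^{\ast}h^{-1}b_2^{\ast}hb_3^{\ast}hb_4^{\ast}c^{-1}$.
By Parikh's theorem, the quadruples of exponents which occur form a semilinear subset of $\mathbb{N}^4$.
Its intersection with the diagonal is again semilinear; see \cite{Gi} for both facts.
So the complement of our set is eventually periodic.
\end{proof}

\begin{proof}[Proof of Theorem~A]
In a group satisfying (2), every soluble subgroup is finitely generated.
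A lamplighter group has an abelian subgroup which is not finitely generated.
So (1) and (2) cannot both hold.

Let $N_\infty$ be the intersection of the groups $N_M$ over all minimal sets $M\subseteq Y$.
Apply Lemma~\ref{lem:attr}(1) with $Z=Y$.
The coordinate projections of $\Omega$ are minimal sets, so $Y$ has an attractor contained in the union of the minimal sets.
Since $G$ acts faithfully on $Y$, Lemma~\ref{lem:attr}(2) gives the following.
\begin{enumerate}
\item[$(\dagger)$] For each $h\in N_\infty\setminus\{1\}$ there exists $w\in G$ such that $h$ and $w$ generate $\langle h\rangle\wr\Z$ in the standard way.
\end{enumerate}
We may therefore assume that $N_\infty=1$.

Among the families of minimal sets which include all the tame ones, choose a family $\mathcal{F}$ minimal subject to the condition that
$$E=\bigcap_{M\in\mathcal{F}}N_M$$
is finite.
If every member of $\mathcal{F}$ is tame, then $G/E$ embeds in a finite direct product of virtually free groups, and (2) holds.

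Otherwise, let $M\in\mathcal{F}$ be wild.
Let $K$ be the intersection of the centralizer $C_G(E)$ with the groups $N_{M'}$ for $M'\in\mathcal{F}\setminus\{M\}$.
Since $C_G(E)$ has finite index, the choice of $\mathcal{F}$ shows that $K$ is an infinite normal subgroup of $G$.
Moreover $K\cap N_M\subseteq E$.
By Lemmas~\ref{lem:normal} and~\ref{lem:attr}(2), there are $h\in K$ and $w\in G$ such that the elements
$$h_i=w^ihw^{-i}\qquad(i\in\Z)$$
act non-trivially on $M$, with pairwise disjoint supports there.
We may replace $w$ by any positive power, so we assume that it centralizes $E$.

Each commutator $[h_i,h_j]$ lies in $K\cap N_M\subseteq E$, and hence commutes with $h$ and $w$.
Apply Lemma~\ref{lem:per} to each element of $E$, and replace $w$ by a further power.
We obtain a single element $c\in E$ such that $[h_i,h_j]=c$ whenever $i<j$.
In the group generated by the $h_i$ all commutators are central, so the commutator is multiplicative in each variable.
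It follows that the elements
$$b_i=h_{2i}h_{2i+1}^{-1}$$
commute with one another.
Hence so do the elements $d_i=b_{2i}b_{2i+1}^{-1}$, which satisfy $w^4d_iw^{-4}=d_{i+1}$.

Let $q$ be the order of $h|_M$.
The restrictions $d_i|_M$ have order $q$ and pairwise disjoint supports.
If $q$ is finite, then $b_i^q$ lies in $E$ and so commutes with $w$.
It is therefore independent of $i$, which gives $d_i^q=1$.
Whether or not $q$ is finite, the $d_i$ thus generate a direct sum of cyclic groups of order $q$, one for each $i$.
So $\langle d_0,w^4\rangle$ is a lamplighter group, and (1) holds.
\end{proof}

There is a converse, which is well known.
Letting copies of $V$ act on the sets $u_1X,\ldots,u_dX$, for pairwise prefix-incomparable strings $u_i$, and permuting these sets, we embed the permutational wreath product $V\wr S_d$ in $V$.
A group with a subgroup $H$ of index $d$ embeds in $H\wr S_d$.
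Since $V$ contains non-abelian free groups, it contains every finitely generated group which virtually embeds in a finite direct product of free groups.

\begin{corollary}\label{cor:A}
Let $G$ be a finitely generated group.
\begin{enumerate}
\item Suppose that $G$ is residually finite or virtually torsion-free, and contains no lamplighter group.
Then $G$ embeds in $V$ if and only if it virtually embeds in a finite direct product of free groups.
This applies in particular when $G\leq \mathrm{GL}_d(\Z)$.
\item If $G$ is torsion-free and embeds in $V$, then $G$ is free or contains $\Z^2$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Under either hypothesis, the finite kernel in Theorem~A meets some subgroup of finite index trivially.
The group $\mathrm{GL}_d(\Z)$ is residually finite, and its soluble subgroups are polycyclic by Mal'cev's theorem.

(2) Suppose that $G$ contains no $\Z^2$.
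Then it contains no lamplighter group, so a subgroup of finite index embeds in a product of $r$ free groups.
Take $r$ as small as possible.
The subgroup then meets every factor non-trivially, which forces $r\leq 1$.
A finitely generated torsion-free virtually free group is free, by Stallings' theorem.
\end{proof}

\begin{remark}{\em
We do not know whether the finite kernel can be dispensed with in Theorem~A for arbitrary $G$.
The theorem does not extend to Brin's higher-dimensional Thompson groups, which come from products of Cuntz groupoids: every right-angled Artin group, and in particular $\Z^2\ast\Z$, embeds in one of them \cite{BBM}.}
\end{remark}

\section{Hyperbolic groups}

In this section we prove Theorem~B.
Let $G$ act acylindrically, with unbounded orbits, on a hyperbolic space.
We quote two facts from \cite[Theorem~1.1 and Corollary~6.9]{O}.
Every subgroup with unbounded orbits contains a loxodromic element.
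Every loxodromic element has infinite order and a virtually cyclic centralizer in $G$.

Call a subgroup $H\leq G$ {\em uniformly infinite} if for each $L$ there is a finite set $P\subseteq G$ which contains more than $L$ elements of every conjugate of $H$.
Infinite normal subgroups have this property.

\begin{lemma}\label{lem:acyl}
With $G$ as above, the following hold.
\begin{enumerate}
\item Every uniformly infinite subgroup contains a loxodromic element.
\item The intersection of two infinite normal subgroups is infinite.
\item If $h$ is loxodromic and $N$ is a finite normal subgroup, then $hN$ has a virtually cyclic centralizer in $G/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $H$ is uniformly infinite and has an orbit $Ho$ of diameter at most $\varepsilon$.
Take $r$ and $L$ from the definition of acylindricity, and then $P$ as above.
Choose an infinite sequence $g_m\in G$ such that the points $g_mo$ are pairwise at distance at least $r$.
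The sets $P\cap g_mHg_m^{-1}$ coincide for two values of $m$.
This gives more than $L$ elements which move both of the corresponding points by at most $\varepsilon$, a contradiction.
So $H$ has unbounded orbits.

(2) Suppose that $N_1$ and $N_2$ are infinite and normal, and that $N_1\cap N_2$ is finite.
By (1), there is a loxodromic element $h\in N_1$.
Its conjugates under $N_2$ lie in $h(N_1\cap N_2)$, so $C_G(h)\cap N_2$ has finite index in $N_2$ and is infinite.
Since $\langle h\rangle$ has finite index in $C_G(h)$, a positive power of $h$ lies in $N_1\cap N_2$.
This is a contradiction.

(3) Let $Q$ be the inverse image in $G$ of the centralizer of $hN$.
The conjugates of $h$ under $Q$ lie in $hN$, so $C_G(h)$ has finite index in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
We have seen that finitely generated virtually free groups embed in $V$.
Conversely, let $G\leq V$ be finitely generated and acylindrically hyperbolic.
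Passing to a subgroup of finite index, we may assume that $G$ is as in Proposition~\ref{prop:prep}.

Suppose that all the groups $N_M$ are infinite.
By Lemma~\ref{lem:acyl}(2) their intersection $N_\infty$ is infinite, and so it contains a loxodromic element $h$.
By $(\dagger)$ the centralizer of $h$ contains $\Z^2$, which is impossible.
Thus $N_M$ is finite for some minimal set $M\subseteq Y$.

Suppose that this $M$ is wild, and take $\Omega$, $\alpha$ and $A$ as in Proposition~\ref{prop:key}.
Then $G^0_A$ is infinite, and we claim that it is uniformly infinite.
Let $P_0$ consist of $L+1$ of its elements.
There is a neighbourhood $\Omega'$ of $\alpha$ in $\Omega$ such that each element of $P_0$ is trivial near all the coordinates of each $z\in\Omega'$.
Finitely many translates $f_i\Omega'$ cover $\Omega$.
If $g\alpha\in f_i\Omega'$, then
$$f_iP_0f_i^{-1}\subseteq G^0_{gA}=gG^0_Ag^{-1}.$$
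So the finite set $\bigcup_if_iP_0f_i^{-1}$ establishes the claim.

By Lemma~\ref{lem:acyl}(1), the group $G^0_A$ contains a loxodromic element $h$.
Since $N_M$ is finite, $h|_M$ has infinite order.
Lemma~\ref{lem:attr}(2), with $Z=M$, shows that the centralizer of $hN_M$ in $G/N_M$ contains $\Z^2$.
This contradicts Lemma~\ref{lem:acyl}(3).

Hence $M$ is tame, and $G/N_M$ has a free subgroup of finite index.
This subgroup lifts to a free subgroup of $G$, which has finite index because $N_M$ is finite.
\end{proof}

\begin{corollary}\label{cor:B}\mbox{}
\begin{enumerate}
\item A hyperbolic group embeds in $V$ if and only if it is virtually free.
In particular, $V$ does not contain the fundamental group of a closed hyperbolic manifold of dimension at least two.
\item A free product of two non-trivial finitely generated groups embeds in $V$ if and only if both factors are virtually free.
\end{enumerate}
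\end{corollary}
\begin{proof}
A hyperbolic group acts acylindrically on its Cayley graph, and a free product acts acylindrically on its Bass--Serre tree.
So each of these groups is either virtually cyclic, and hence virtually free, or is covered by Theorem~B.
The manifold groups in (1) are torsion-free of cohomological dimension at least two, so they are not virtually free.
For (2), a free product of two finitely generated groups is virtually free precisely when both factors are.
\end{proof}

Taking the factors in (2) to be $\Z^2$ and $\Z$ recovers the non-embedding theorem of Bleak and Salazar-D\'{\i}az \cite{BS}, which was not used in our proofs.

\end{document}
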